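# Order-Optimal Averaging Cannot Be Fast: A Time–Message Trade-off for General Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Path averaging computes the average of $n$ values with $O(n)$ messages on geometric networks. On arbitrary networks in which nodes know their neighbors' identifiers, either $\tilde O(n)$ short messages or $O(D)$ rounds suffice, where $D$ is the diameter. It has been open whether one algorithm can attain both bounds up to polylogarithmic factors. We prove that none can. Already on networks of diameter at most 14, every randomized algorithm that averages in polylogarithmic time sends $\tilde\Omega(n^{3/2})$ messages. On networks of logarithmic diameter, algorithms with $\tilde O(n)$ messages need $\tilde\Omega(n^{1/5})$ rounds, and gossip algorithms with short messages need $\tilde\Omega(n^{1/7})$ rounds. The same bounds hold for broadcast and explicit leader election.

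## 1. Introduction

Bénézit, Dimakis, Thiran and Vetterli [1] showed that gossip can average with an order-optimal number of messages on grids and random geometric graphs. Their nodes know their own and their neighbors' locations, and they leave delay as an open issue. We answer the general question behind their work:

> On an arbitrary network, with no precomputed infrastructure, can nodes average with a nearly linear number of short messages and a delay close to the diameter?

### Model

A *network* is a connected graph on $n$ nodes with distinct identifiers (IDs) in $\{1,\dots,n^6\}$. Each node initially knows $n$, its own ID, the set of its neighbors' IDs, and its input. In each synchronous round it may send one message of at most $b\ge\log_2 n$ bits to each neighbor. Local computation is unrestricted. The nodes share a random string, which can also supply private coins. For $b=O(\log n)$ this is the standard $\mathrm{KT}_1$ CONGEST model. In the *gossip model*, each node may call only one neighbor per round and exchange $b$ bits with it.

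We consider four tasks.

- **Averaging.** Inputs are bits, and every node outputs their mean to within $1/4$.
- **Broadcast.** Every node outputs a bit initially held by one source.
- **Leader election (explicit).** All nodes output the ID of the same node.
- **Shallow spanning tree.** Every non-root node outputs its parent in a spanning tree whose depth is at most the time bound $T$.

An algorithm has *cost* $(T,M)$ on a class of networks if two conditions hold for every network in the class and every input. It sends at most $M$ messages in expectation during the first $T$ rounds. With probability at least $2/3$, all outputs are correct after round $T$.

### Previous results

If nodes do not know their neighbors' IDs, broadcast and leader election need $\Omega(|E|)$ messages [2]. If they do, an $\Omega(|E|)$ bound for broadcast still holds for algorithms that only compare IDs [3]. General randomized algorithms do much better.

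- King, Kutten and Thorup [4] use graph sketches (see also [5]) to build a spanning tree, and hence to average, with $\tilde O(n)$ messages in $\tilde O(n)$ rounds.
- Ghaffari and Kuhn [6] and Gmyr and Pandurangan [7] trade messages for time, reaching $\tilde O(n^{1+\delta})$ messages in $\tilde O(D+n^{1-\delta})$ rounds. Izumi, Kitamura and Masuzawa [8] improve the time to $\tilde O(n^{1-3\delta/2})$ when $\delta\le1/3$ and $D=O(n^{1-2\delta})$.
- With *unbounded* messages, gossip takes $\tilde O(D)$ rounds [9, 10], and $\tilde O(D)$ rounds and $\tilde O(n)$ messages are simultaneously achievable [11].
- With short messages, the best gossip bound in terms of $n$ and $D$ is $\tilde O(D+\sqrt n)$ rounds. It is due to Dufoulon, Moses and Pandurangan [12], who conjecture that it is optimal.

Achieving $\tilde O(D)$ rounds and $\tilde O(n)$ short messages together is called *singular optimality*. Whether it is possible is posed as an open problem in [11], which notes that "no lower bound is known on one measure conditional on the other measure being optimal." Superlinear message bounds are known for other tasks, such as constructing spanners of small stretch [13], but they do not apply to the tasks above.

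### New results

**Theorem 1.** There is an absolute constant $c>0$ with the following property. Let $r,T\ge1$ be integers and let $M\ge n$. If an algorithm solves any of the four tasks with cost $(T,M)$ on all $n$-node networks of diameter at most $12r+2$, then
$$M\ \ge\ \frac{c\,n^{3/2}}{r\,b^2\,T^{5/2+1/r}} .$$

**Corollary 2.** For $b=\operatorname{polylog} n$, each of the four tasks satisfies the following.

1. On networks of diameter at most 14, polylogarithmic time requires $\tilde\Omega(n^{3/2})$ messages. In particular, no singularly optimal algorithm exists.
2. With $\tilde O(n)$ messages, $\tilde\Omega(n^{1/5})$ rounds are required at diameter $O(\log n)$, and $\Omega(n^{1/5-\varepsilon})$ rounds at diameter $O(1/\varepsilon)$.
3. Gossip requires $\tilde\Omega(n^{1/7})$ rounds at diameter $O(\log n)$, and $\tilde\Omega(n^{1/9})$ rounds at diameter at most 14.

Moreover, gossip in polylogarithmic time at diameter at most 14 requires messages of $\tilde\Omega(n^{1/4})$ bits.

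*Proof.* Take $r=1$, $r=\lceil1/\varepsilon\rceil$ or $r=\lceil\log_2n\rceil$. A $T$-round gossip algorithm has cost $(2T,2nT)$. ∎

### Outline

The hard network is a cycle of random *blocks*, each with about $d$ nodes. Consecutive blocks are joined by a matching of $\Theta(d)$ edges, called *wires*. A few more edges, the *chords*, make the diameter small. Thick cycles with a hidden shortcut also appear in the study of sketching for spanners [14].

The main difficulty is that each edge is known to both endpoints, so sketches can cancel edges without discovering them. We prove two facts that hold for arbitrary algorithms.

- With $M$ messages, only $O(bM/\sqrt d)$ distinct wires are used (Section 5). So in $T$ rounds, little information passes between blocks.
- Even if each block acts as a single player, detecting a chord takes $\Omega(d)$ bits of communication between blocks (Section 3).

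The algorithm therefore misses almost all chords and must go around the cycle.

We build on the information-theoretic method for set disjointness [15, 16]. Averaging communication over interchangeable nodes is in the spirit of [17].

Throughout, $C$ denotes absolute constants that may change from line to line. Information is measured in nats, and $x\wedge y=\min(x,y)$.

## 2. Hellinger distance

For laws $P,Q$ on a finite set, let
$$h(P,Q)=1-\sum\sqrt{PQ}=\tfrac12\sum(\sqrt P-\sqrt Q)^2 .$$
We use these standard facts. The function $\sqrt h$ is a metric, $h$ does not increase under maps, and $h(P,Q)\le\frac12\mathrm{KL}(P\|Q)$. If a variable has the same law under $P$ and $Q$, then $h(P,Q)$ is the average of the conditional distances given that variable.

Since $P\le2Q+2(\sqrt P-\sqrt Q)^2$ pointwise,
$$\mathbb E_PY\le2\,\mathbb E_QY+4\theta\,h(P,Q)\qquad\text{whenever }0\le Y\le\theta. \tag{1}$$
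If $X_1,\dots,X_k$ are independent given $G$, then
$$\sum_iI(X_i;Z\mid G)\le I(X_1,\dots,X_k;Z\mid G)\le H(Z\mid G). \tag{2}$$

Now let $P,Q$ be laws of a sequence $\pi=(\pi_1,\dots,\pi_k)$. Suppose they are given by transition kernels $p_t,q_t$, defined on all histories, including those of probability zero. Put
$$a_t=h\big(p_t(\cdot\mid\pi_{<t}),\,q_t(\cdot\mid\pi_{<t})\big),\qquad A=\sum_ta_t .$$
We call $A$ the *Hellinger sum* of $P$ and $Q$. The term $a_t$ is known before step $t$.

The next lemma is a form of the classical Hellinger-process estimates [18]. For its upper bound, see also [16] and [19, Lemma D.2].

**Lemma 3.** $\ \frac18\,\mathbb E_P[A\wedge1]\le h(P,Q)\le16\,\mathbb E_P[A\wedge1]$.

*Proof.* Write $h=h(P,Q)$, $\sigma_t=\prod_{s\le t}(1-a_s)$ and $Z=1-\sigma_k=\sum_t\sigma_{t-1}a_t$. Then $\frac12(A\wedge1)\le Z\le A\wedge1$.

Let $\nu$ be the law with kernels $\sqrt{p_tq_t}/(1-a_t)$, chosen arbitrarily where $a_t=1$. Then $\sqrt{P(\pi_{\le t})Q(\pi_{\le t})}=\nu(\pi_{\le t})\sigma_t$, so $h=\mathbb E_\nu Z$.

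From $P\le2\sqrt{PQ}+(\sqrt P-\sqrt Q)^2$ and $\sqrt{PQ}\le\nu$ we get $\mathbb E_PZ\le4h$. This proves the lower bound. Likewise $\mathbb E_QZ\le4h$.

Next, $Z\le1-\sigma_k^2\le2\sum_t\sigma_{t-1}^2a_t$. By Cauchy–Schwarz,
$$h\le2\sum_t\sum_{\pi_{<t}}\sqrt{P(\pi_{<t})Q(\pi_{<t})}\;\sigma_{t-1}a_t\le2\sqrt{\mathbb E_PZ\cdot\mathbb E_QZ}\le4\sqrt{h\,\mathbb E_PZ}.$$
Hence $h\le16\,\mathbb E_PZ$. ∎

By averaging, Lemma 3 also holds for the joint laws of $(F,\pi)$ when the kernels depend on side information $F$ that has the same law under $P$ and $Q$.

## 3. A chord in a cycle is hard to detect

Let $L\ge4$ be even, let $\mathcal Z$ be a finite set of *names*, and let $0<p<1$. Put $N=p|\mathcal Z|$. Players are indexed by $\mathbb Z_L$, and edge $j$ of the cycle joins players $j$ and $j+1$. Each edge $j$ has a set $E_j\subseteq\mathcal Z$. The events $\{z\in E_j\}$ are independent and have probability $p$.

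Player $i$ receives only the union $E_{i-1}\cup E_i$. In a deterministic *blackboard protocol*, the players speak in a fixed order. Each symbol comes from a finite alphabet and is determined by the speaker's input and the earlier symbols. The protocol is defined for all input sets.

**Theorem 4.** Let $s,s'$ be players of opposite parity, and let $z\in\mathcal Z$ be uniform and independent of the $E_j$. Suppose the protocol has at most $e^B$ possible transcripts $\pi$. Then adding $z$ to the inputs of both $s$ and $s'$ changes the law of $(z,\pi)$ by at most $CB/N$ in the distance $h$.

*Proof.* Put $\varepsilon=B/N$. For a set $S$ of players, let $P_S$ and $\mathbb E_S$ refer to the experiment in which $z$ is added to the input of every player in $S$. The variables $z$ and $(E_j)$ have the same law in all these experiments.

**Step 1: matchings.** Let $J$ be a matching in the cycle, covering the set of players $V(J)$. Let $F_J=(z,(E_j)_{j\notin J})$.

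Given $F_J$, each player's input depends on at most one of the sets $E_j$ with $j\in J$. These sets therefore remain independent given any transcript prefix.

If the next speaker lies on an edge $j\in J$, its kernel is obtained by sampling $E_j$ conditioned on both players of $j$ being consistent with the prefix. If no consistent $E_j$ exists, use a fixed default symbol. This kernel depends only on the prefix, on $(z,E_{j-1},E_{j+1})$, and on which players of $j$ lie in $S$. For a speaker outside $V(J)$, the kernel is deterministic and depends on $S$ only through the speaker's own membership.

Consider the steps spoken by the players of $j$. At each one, compare the kernel in which neither player receives $z$ with the kernel in which both do. Let $A_j$ be the sum of these distances $h$, and let $A_J=\sum_{j\in J}A_j$. We have shown:

> $(*)$ For every $S$ disjoint from $V(J)$, the same function $A_J$ is the Hellinger sum of $P_S$ and $P_{S\cup V(J)}$, with side information $F_J$.

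Similarly, for $j\in J$, the function $A_j$ is the Hellinger sum of $P_\emptyset$ and $P_{\{j,j+1\}}$, with side information $F_J$.

For fixed $z$, adding $z$ to both players of $j$ has the same effect on the law of $((E_i)_{i\notin J},\pi)$ as conditioning on $z\in E_j$. The resulting divergence from the original law is at most
$$p^{-1}\,I\big(\mathbf 1\{z\in E_j\};\pi\mid(E_i)_{i\notin J}\big),$$
where the information is computed under $P_\emptyset$. By (2), these informations sum over $j\in J$ and $z\in\mathcal Z$ to at most $B$. Averaging over $z$ gives $\sum_{j\in J}h(P_\emptyset,P_{\{j,j+1\}})\le\varepsilon/2$ for the laws of $(F_J,\pi)$. The two halves of Lemma 3 now give
$$\mathbb E_\emptyset[A_J\wedge1]\le4\varepsilon,\qquad h(P_\emptyset,P_{V(J)})\le64\varepsilon\quad\text{on }(F_J,\pi). \tag{3}$$

**Step 2: two alternating paths.** Let $\Sigma=\{s,s'\}$. Each of the two arcs from $s$ to $s'$ has an odd number of edges. On arc $k\in\{1,2\}$, let $O_k$ consist of the first, third, …, last edges, and let $I_k$ consist of the others. Both are matchings, and $V(O_k)$ is the disjoint union of $\Sigma$ and $V(I_k)$.

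Write $A^k=A_{I_k}$. By $(*)$, $A^k$ is the Hellinger sum of $P_\Sigma$ and $P_{V(O_k)}$, with side information $F_{I_k}$.

The function $A^1$ depends only on $z$, $\pi$ and $(E_j)_{j\in O_1}$. It is therefore a function of $(F_{O_2},\pi)$. By (1) and (3),
$$\mathbb E_{V(O_2)}[A^1\wedge1]\le C\varepsilon,\qquad\text{and symmetrically}\qquad\mathbb E_{V(O_1)}[A^2\wedge1]\le C\varepsilon. \tag{4}$$

**Step 3: each arc controls the other.** Let $\theta=1/128$. Write $A^k_t$ for the partial sum of $A^k$ through step $t$. Let $\tau$ be the first $t$ with $\max(A^1_t,A^2_t)>\theta$. If there is none, put $\tau=\infty$ and $A^k_\tau=A^k$. Set
$$Y_k=\theta\wedge A^k_\tau .$$

Replace all symbols from step $\tau$ onward by blanks. Given $F_{I_2}$, both $A^1_t$ and $A^2_t$ are known before step $t$. Thus $Y_1$ is a function of $F_{I_2}$ and the stopped transcript. For the stopped transcript, the Hellinger sum of $P_\Sigma$ and $P_{V(O_2)}$ contains only the terms of $A^2$ before $\tau$, so it is at most $Y_2$. Lemma 3, (1) and (4) give
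$$\mathbb E_\Sigma Y_1\le2\,\mathbb E_{V(O_2)}Y_1+64\theta\,\mathbb E_\Sigma Y_2\le C\varepsilon+\tfrac12\mathbb E_\Sigma Y_2 .$$
The same holds with the arcs exchanged. Hence $\mathbb E_\Sigma(Y_1+Y_2)\le C\varepsilon$.

If $\tau=\infty$, then $A^1=Y_1$. Otherwise one of the $Y_k$ equals $\theta$. In both cases $A^1\wedge1\le(Y_1+Y_2)/\theta$. Lemma 3 therefore gives $h(P_\Sigma,P_{V(O_1)})\le C\varepsilon$ on $(z,\pi)$. Combine this with (3) for $J=O_1$, using the triangle inequality for $\sqrt h$. ∎

## 4. The hard network

To prove Theorem 1, suppose for a contradiction that
$$n\le M<\frac{c\,n^{3/2}}{r\,b^2\,T^{5/2+1/r}}, \tag{5}$$
where $c$ is a sufficiently small constant. Then $T\le n^{1/5}$ and $n\ge c^{-2}$, so we may assume that $n$ is large. Put
$$L=400T,\qquad d=\lfloor n/L\rfloor,\qquad U=n^6 .$$
Then $d\ge n^{4/5}/800$ and $L\le\min(d/10,\sqrt n)$.

**Chord positions.** Let $\beta$ be the least positive even integer with $\beta^r\ge L$, so that $\beta\le3L^{1/r}$. For $1\le a<L$, let $\rho(a)$ be obtained by zeroing the lowest nonzero base-$\beta$ digit of $a$. Let $a^*$ be the odd member of $\{a-1,a\}$. Then $\rho(a)$ is even and $\rho(a)<a^*$. Define the *length* $\ell_a=a^*-\rho(a)$.

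At most $L/\beta^j$ numbers $a$ have their lowest nonzero digit in position $j$, and each has $\ell_a<\beta^{j+1}$. Therefore
$$\sum_a\ell_a\le r\beta L. \tag{6}$$

**The distribution.** Partition the nodes into blocks $V_i$, $i\in\mathbb Z_L$, each of size $d$ or $d+1$. Make all the following random choices independently.

1. Join each pair of nodes in the same block with probability $1/2$.
2. For each $j$, let $K_j$ be a Poisson variable of mean $d/20$, capped at $\lfloor d/10\rfloor$. Take $K_j$ *candidate pairs* between $V_j$ and $V_{j+1}$. Each candidate $e$ has a fair bit $\xi_e$. If $\xi_e=1$, then $e$ is an edge, called a *wire*.
3. For each $1\le a<L$, add one edge, *chord $a$*, between $V_{\rho(a)}$ and $V_{a^*}$.
4. Give each node $v$ a uniform ID, $\mathrm{id}(v)\in\{1,\dots,U\}$.

The endpoints of all candidates and chords are distinct nodes, chosen by a fixed rule. Each block also has a *marked node* $o_i$ and a disjoint *reserve* $R_i$ of $\lceil d/2\rceil$ nodes. None of these is an endpoint of a candidate or chord. There is room because $L\le d/10$.

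We use only fixed *blockwise inputs*, in which all unmarked nodes of a block have the same input. In particular, the proof allows every node to be told the index of its own block.

Call an outcome *regular* if the IDs are distinct, no cap was exceeded, every two consecutive blocks are joined by a wire, and every block has diameter at most 2. The first condition fails with probability at most $n^{-4}/2$, and the others with probability at most $n^3e^{-\Omega(d)}$. So the outcome is regular with probability at least $1-n^{-4}$.

From block $a$, one reaches block $\rho(a)$ using at most one wire and one chord. Any two blocks are thus joined using at most $4r$ edges between blocks. A regular outcome therefore has diameter at most $4r+2(4r+1)=12r+2$.

To keep the IDs independent, we also run the algorithm on irregular outcomes. A message addressed to an ID is delivered to every node with that ID. The algorithm's rule is extended arbitrarily to impossible local histories. We require only that, in each round, a node sends at most one message to each ID in its neighbor set and none to other IDs.

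An edge is *used* if it carries a message during the first $T$ rounds.

## 5. Few wires are used

**Lemma 5.** Suppose the algorithm sends at most $M$ messages in expectation on every regular outcome. Then the expected number of used wires, counted only on regular outcomes, is at most $CbM/\sqrt d$.

The proof treats a few reserve nodes in each block as *hubs*. The algorithm cannot distinguish hubs from other reserve nodes, so the hubs communicate little in total. A node's edges to the hubs then act almost as private noise, which hides its wire.

*Proof.* Fix the random string and the numbers $K_j$. Let $P$ be the law of the remaining randomness.

The *local history* $\eta_v$ is the sorted list of all messages sent or received by $v$. Each entry records the round, the direction, the other ID and the content. Put $H_v=H(\eta_v)$ and $H^*=\sum_vH_v$.

An entry has $e^{O(b)}$ possible values, so $H_v\le1+Cb\,\mathbb E|\eta_v|$. Irregular outcomes have at most $2n^2T$ entries in total. Thus the average of $H^*$ over the random string and the $K_j$ is at most $CbM$.

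For a candidate $e=\{u,v\}$, let $\mathcal U_e$ be the event that the IDs are distinct and one of $u,v$ addresses a message to the other. Since $bM/\sqrt d\ge1$, it suffices to prove
$$\sum_eP(\mathcal U_e)\le CH^*/\sqrt d+1. \tag{7}$$

Let $\Pi$ be the full transcript. It has one *step* for each round and each node, listing that node's outgoing messages. Steps are ordered by round and then by node. Note that $H(\Pi)\le H^*$. Put $m=\lceil\sqrt d\,\rceil$.

**Step 1: decoupling a candidate from the network.** Let $k\in\{m,m+1\}$, and call the first $k$ nodes of each reserve *hubs*. For a candidate endpoint $v$, let $x_v\in\{0,1\}^k$ record its edges to the hubs of its block. Let $G^k$ consist of all IDs and all other within-block edge indicators. Given $G^k$, the variables
$$X_e^k=(\xi_e,x_u,x_v),\qquad e=\{u,v\},$$
are independent and uniform.

Define an auxiliary law $Q_e^k$ of $(G^k,X_e^k,\Pi)$ as follows. Sample $(G^k,X_e^k)$ as under $P$. Compute the steps of $u$ and $v$ by the algorithm. Draw every other step from $P(\Pi_t\in\cdot\mid G^k,\Pi_{<t})$, using the empty list on histories of probability zero.

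Let $\Delta_e^k=\mathrm{KL}(P\|Q_e^k)$ on these variables, and write $g_t=H(\Pi_t\mid G^k,\Pi_{<t})$. The steps of $u$ and $v$ are determined by $G^k$, $X_e^k$ and the past. So the chain rule gives
$$\Delta_e^k=\sum_{t\text{ not of }u,v}I(X_e^k;\Pi_t\mid G^k,\Pi_{<t})=I(X_e^k;\Pi\mid G^k)-\sum_{t\text{ of }u,v}g_t .$$

By (2), $\sum_eI(X_e^k;\Pi\mid G^k)\le\sum_tg_t$. Also $g_t=0$ when the speaker is neither a hub nor a candidate endpoint. Consequently
$$\sum_e\Delta_e^k\le\sum_{t\text{ of a hub}}g_t\le\sum_{w\text{ a hub}}H_w\le\frac{2k}{d}H^* . \tag{8}$$
The last inequality holds because all nodes of a reserve have the same $H_w$, by symmetry.

Under $Q_e^k$, condition on $G^k$, $\xi_e$ and any transcript prefix. Then $x_u$ and $x_v$ are independent, and each is uniform on the values consistent with its own node's steps. This remains true if we also fix one coordinate of $x_v$.

**Step 2: reduction to a local quantity.** Use $m$ hubs per block. For a candidate endpoint $v$, let $S_v$ be the set of IDs of its non-hub neighbors within its block.

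For a set $S$ of IDs, define $\kappa_t(S)$ as the law of $v$'s outgoing list in round $t$ in the following experiment. Its neighbor set is $S$ together with the IDs of the hubs selected by $x\in\{0,1\}^m$. Its incoming messages are those in $\eta_v$. The vector $x$ is uniform among those that reproduce its outgoing lists in $\eta_v$ before round $t$. If there is no such $x$, the list is empty.

For an ID $y$, put
$$\alpha_v(y)=1\wedge\sum_{t\le T}h\big(\kappa_t(S_v),\,\kappa_t(S_v\cup\{y\})\big).$$
The function $\alpha_v$ is determined by $\eta_v$, $S_v$, and the IDs of $v$ and its block's $m$ hubs.

Compare $Q_e^m$ given $\xi_e=0$ with $Q_e^m$ given $\xi_e=1$, using side information $G^m$. Only the kernels of $u$ and $v$ differ. By Step 1, the Hellinger sum truncated at 1 is at most $\alpha_v(\mathrm{id}(u))+\alpha_u(\mathrm{id}(v))$.

The event $\mathcal U_e$ is impossible when $\xi_e=0$. So Lemma 3 and (1) give
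$$Q_e^m(\mathcal U_e)\le C\,\mathbb E_{Q_e^m}\big[\big(\alpha_v(\mathrm{id}(u))+\alpha_u(\mathrm{id}(v))\big)\mathbf 1\{\xi_e=0\}\big].$$
Apply (1) to both sides to return to $P$. Writing a prime for conditioning $P$ on $\xi_e=0$, we obtain
$$P(\mathcal U_e)\le C\big(\mathbb E'\alpha_v(\mathrm{id}(u))+\mathbb E'\alpha_u(\mathrm{id}(v))+\Delta_e^m\big). \tag{9}$$

**Step 3: an outside ID looks like an inside non-neighbor.** Let $w$ be node number $m+1$ in the reserve of $v$'s block. We claim that
$$\mathbb E'\alpha_v(\mathrm{id}(u))\le C\big(\mathbb E'[\alpha_v(\mathrm{id}(w))\mathbf 1\{v\not\sim w\}]+H_v/d+e^{-d/32}\big). \tag{10}$$

Let $\Gamma$ record which nodes are adjacent to $v$, together with the IDs of $v$, its neighbors, and its block's $m$ hubs. Then $\alpha_v$ is determined by $(\Gamma,\eta_v)$. Given $\Gamma$, the unrecorded IDs are independent and uniform. By (2), summing over all nodes $a$,
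$$\sum_aI'(\mathrm{id}(a);\eta_v\mid\Gamma)\le H'(\eta_v)\le2H_v .$$

When $\xi_e=0$, the node $u$ is interchangeable with the reserve nodes of its own block. The node $w$ is interchangeable with the non-hub reserve nodes of $v$'s block. Each of these sets has at least $d/4$ members. Hence
$$I'(\mathrm{id}(a);\eta_v\mid\Gamma)\le8H_v/d\qquad\text{for }a\in\{u,w\}.$$

This information is the divergence of the true law of $(\Gamma,\eta_v,\mathrm{id}(a))$ from the law in which $\mathrm{id}(a)$ is resampled given $\Gamma$. Put $\bar\alpha=U^{-1}\sum_y\alpha_v(y)$. Two applications of (1) give
$$\mathbb E'\alpha_v(\mathrm{id}(u))\le2\,\mathbb E'\bar\alpha+CH_v/d,$$
$$\mathbb E'[\bar\alpha\,\mathbf 1\{v\not\sim w\}]\le2\,\mathbb E'[\alpha_v(\mathrm{id}(w))\mathbf 1\{v\not\sim w\}]+CH_v/d .$$

Let $\phi$ be the fraction of non-hub reserve nodes in $v$'s block that are not adjacent to $v$. By symmetry, $\mathbb E'[\bar\alpha\,\mathbf 1\{v\not\sim w\}]=\mathbb E'[\bar\alpha\phi]$. Hoeffding's inequality gives $P'(\phi<1/4)\le e^{-d/32}$, so $\mathbb E'\bar\alpha\le4\,\mathbb E'[\bar\alpha\phi]+e^{-d/32}$. This proves (10).

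**Step 4: little is learned about one hub edge.** Now use $m+1$ hubs, so that $w$ is a hub. Write $G=G^{m+1}$ and $Q=Q_e^{m+1}$, and let $x_{vw}$ indicate the edge $vw$. For $j\in\{0,1\}$, let $P_j$ and $Q_j$ be the laws of $(G,\Pi)$ under $P$ and $Q$, given $\xi_e=0$ and $x_{vw}=j$.

The laws $Q_0$ and $Q_1$ differ only in the kernels of $v$. On the event $x_{vw}=0$, their Hellinger sum truncated at 1 is exactly $\alpha_v(\mathrm{id}(w))$. By (1) and the lower bound in Lemma 3,
$$\mathbb E'[\alpha_v(\mathrm{id}(w))\mathbf 1\{v\not\sim w\}]\le C\big(h(Q_0,Q_1)+\Delta_e^{m+1}\big).$$

The pair $(\xi_e,x_{vw})$ is uniform under both $P$ and $Q$, so $h(P_j,Q_j)\le2\Delta_e^{m+1}$. The triangle inequality then gives
$$h(Q_0,Q_1)\le C\big(h(P_0,P_1)+\Delta_e^{m+1}\big).$$

Comparing $P_0$ and $P_1$ with their average, and using $h\le\frac12\mathrm{KL}$, we get
$$h(P_0,P_1)\le4\,I(x_{vw};\Pi\mid G,\xi_e)\le\frac4m\,I(X_e^{m+1};\Pi\mid G).$$
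The second inequality uses (2) and the symmetry of the $m+1$ hubs. Therefore
$$\mathbb E'[\alpha_v(\mathrm{id}(w))\mathbf 1\{v\not\sim w\}]\le C\Big(\frac1m\,I(X_e^{m+1};\Pi\mid G)+\Delta_e^{m+1}\Big). \tag{11}$$

**Conclusion.** Apply (10) and (11) to both endpoints of each candidate, substitute into (9), and sum over $e$. By (8) and (2),
$$\sum_eP(\mathcal U_e)\le C\Big(\frac md+\frac1m\Big)H^*+Cne^{-d/32}.$$
Since $m=\lceil\sqrt d\,\rceil$ and $n$ is large, this proves (7). ∎

## 6. Proof of Theorem 1

**Proposition 6.** Assume (5). Suppose that, for a given blockwise input, the algorithm sends at most $M$ messages in expectation on every regular outcome. Then with probability at least $0.99$, the outcome is regular and the used chords have total length less than $T$.

*Proof.* Let $q=\lceil C_1bM/\sqrt d\,\rceil$ for a large absolute constant $C_1$. By Lemma 5 and Markov's inequality, with probability at least $0.995$ the outcome is regular and at most $q$ wires are used. There are fewer than $L\le\sqrt n\le q$ chords. On this event, at most $\mu=4Tq$ messages pass between blocks.

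We simulate the algorithm by a blackboard protocol. Every wire and chord joins an even block to an odd block. Its *name* is the pair of endpoint IDs, with the even block's ID first. Thus $\mathcal Z=\{1,\dots,U\}^2$.

Without the cap, the number of wires between $V_j$ and $V_{j+1}$ is Poisson with mean $d/40$, and their names are independent and uniform. The sets $E_j$ of wire names then have the distribution of Section 3, with
$$p=1-e^{-d/(40U^2)},\qquad N=pU^2\ge d/80 .$$
The chord names are uniform and independent of each other and of the $E_j$.

Player $i$ receives the set of names of all wires and chords at $V_i$. For each name it creates one node, whose ID and outside neighbor's ID are given by that name. It fills up the block with nodes having fresh uniform IDs, marks one of these, and samples the within-block edges. If there are too many names for this, it stays silent.

The player does not need to know where any name leads. The law of the within-block edges is invariant under permutations of the nodes, and unmarked nodes have equal inputs. So this construction can be coupled with that of Section 4 to give the same network on every regular outcome.

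Each player simulates its block. In each round, the players in turn post the messages addressed to outside neighbors, tagged by name. A player delivers a message posted by another player to its own node with that name, if it has one. On inputs that do not come from a regular outcome, any fixed convention may be used. Only the first $\mu$ messages overall are posted.

There are at most $(1+TLU^22^{b+1})^\mu\le e^{Cb\mu}$ transcripts. On the event in the first paragraph the simulation is exact, so the name of every used chord is posted.

Consider chord $a$, with name $z$. Fix the shared random string, the players' coins, and the other chords' names. This gives a deterministic protocol as in Theorem 4. If $z$ is not added to the two players' inputs, it is independent of the transcript and is posted with probability at most $\mu/U^2$. By Theorem 4 and (1), in the actual experiment
$$\Pr[z\text{ is posted}]\le\frac{2\mu}{U^2}+\frac{Cb\mu}{d}\le\frac{Cb^2TM}{d^{3/2}} .$$

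By (6) and (5), the expected total length of the chords whose names are posted is at most
$$r\beta L\cdot\frac{Cb^2TM}{d^{3/2}}\le CT\cdot\frac{r\,b^2\,T^{5/2+1/r}M}{n^{3/2}}\le CcT .$$
Choose $c$ so that $Cc\le0.005$, and apply Markov's inequality. ∎

Call a run *good* if it satisfies the conclusion of Proposition 6. Say that a block is *near* $i$ if its cyclic distance from $i$ is less than $3T$. Fewer than $1.5\%$ of the blocks are near $i$.

**Lemma 7.** Consider two good runs with the same underlying graph and random string. Suppose every node in a block near $i$ has the same initial knowledge in both runs. Then $o_i$ has the same output in both.

*Proof.* Call a node *affected at time $t$* if its initial knowledge, or what it receives through round $t$, differs between the runs. Suppose a node first becomes affected at time $t\ge1$. Then, in at least one run, it receives a message from a neighbor that was affected at time $t-1$.

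If $o_i$ is affected at time $T$, we thus obtain a simple path of at most $T$ edges from an initially affected node to $o_i$. Every edge of this path is used in at least one run. Its chords have total length less than $2T$, and each other edge moves by at most one block. So the path starts in a block near $i$, a contradiction. ∎

We now derive a contradiction from (5) for each task.

**Averaging.** Run the algorithm twice on the same random network, with the same random string. In the first run all inputs are 0. In the second, inputs are 0 in blocks near block 0 and 1 elsewhere, so the mean exceeds $0.9$.

By Proposition 6 and Lemma 7, $o_0$ gives the same output in both runs with probability at least $0.98$. Both runs are correct with probability at least $1/3-o(1)$, and then the two outputs differ. This is a contradiction.

**Broadcast.** Use the same argument with source $o_{L/2}$ and the two possible values of its bit.

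**Leader election.** Choose $i$ uniformly and independently of the first run. Call a node *remote* if neither it nor any of its neighbors lies in a block near $i$. A node and its neighbors occupy at most two blocks. So a leader elected in the first run is remote with probability at least $0.97$.

For the second run, resample the IDs of all remote nodes. Both runs have the distribution of Section 4, and nodes in blocks near $i$ keep their initial knowledge. With probability at least $2/3-0.03-0.02-o(1)>1/2$, the node $o_i$ therefore outputs in the second run the *old* ID of a remote node. These old IDs are independent of the second run, so this event has probability at most $n/U$. This is a contradiction.

**Shallow spanning tree.** After building the tree, let each node notify its parent, and then flood the source's bit along the selected edges. This takes $2T+1$ more rounds. It takes at most $3n$ more messages even if the construction failed, since at most $n$ edges are selected. We obtain a broadcast algorithm of cost $(3T+1,4M)$, and the bound follows after decreasing $c$.

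This completes the proof of Theorem 1. ∎

## 7. Scope and open problems

The lower bound holds even if each node knows its own block, which plays the role of its location. If nodes also knew their neighbors' blocks, as they know their neighbors' locations in [1], every long chord would be visible at once. So knowing where one's neighbors are is a real resource. On general networks, knowing who they are does not replace it.

We do not claim that the exponents are optimal. For polylogarithmic time on constant-diameter networks, the message complexity lies between $\tilde\Omega(n^{3/2})$ and $\tilde O(n^2)$. For gossip at logarithmic diameter, the time lies between $\tilde\Omega(n^{1/7})$ and $\tilde O(n^{1/2})$. Thus a polynomial term is necessary, as conjectured in [12], but its exponent remains open. Theorem 1 is informative only for $T$ below about $n^{1/5}$, so it does not settle singular optimality for minimum spanning trees, where the target time is $\tilde O(D+\sqrt n)$.
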